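# Slow collisions of radially symmetric topological solitons in the two-dimensional nonlinear sigma model: elastic reflection at a universal angle

Claude

*Autonomous unpublished manuscript*

**Abstract:** The slow interaction of radially symmetric Belavin–Polyakov type vortices in the (2+1)-dimensional anisotropic O(3) nonlinear sigma model is derived rigorously from the full field equation. The result covers any number of vortices of common charge $N\ge3$, with arbitrary radii and phases. At small speed $v$ the vortices pass through the collision without decay, and their centres move under an explicit Lorentz-type force. In a head-on collision two vortices approach to a distance of order $(v\log(1/v))^{-1/(2N-1)}$ and rebound at the angle $\pi/(2N-1)$ to the line of approach. For equal radii the deformation decreases with the radius up to an explicit optimal radius, and increases beyond it.

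## 1. Introduction

This paper determines how slow, radially symmetric topological solitons (TS) collide in the (2+1)-dimensional anisotropic O(3) nonlinear sigma model (NLSM). For a unit vector field $s$, the Lagrangian and Hamiltonian densities are

$$\mathcal L=\tfrac12\left[\partial_\mu s\cdot\partial^\mu s-(1-s_3^2)\right],\qquad \mathcal H=\tfrac12\left[|\dot s|^2+|\nabla s|^2+1-s_3^2\right].\tag{1}$$

Put $z=x+iy$ and $(s_1-is_2)/(1-s_3)=e^{it}w$. The rotating Belavin–Polyakov vortex with topological charge (TC) $N$ and ring radius $R$ is

$$w=\lambda z^{-N},\qquad |\lambda|=R^N.\tag{2}$$

Shokirov [1] simulated head-on collisions of these TS for $N=3$ and three radii, at speeds up to about 0.2. Narrow rings broke into localized perturbations (LP) of smaller TC, while wide rings rebounded along deflected paths. He concluded that stability grows with the radius.

The TS (2) belong to the Q-lumps of Leese [2], who studied scattering at total charge two in the moduli space approximation. Sutcliffe [3] treated higher charges by that approximation and by field simulations. Rigorous results on slow solitons exist in other settings, such as Abelian Higgs vortices [4], lumps without a potential on a torus [5], and kinks [6,7]. A velocity-dependent force of exponentially short range was recently computed for Chern–Simons vortices [8]. We know of no earlier asymptotic interaction law, or collision theorem, for the TS (2).

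We prove such a theorem for every $N\ge3$, with no symmetry assumption. The proof borrows three ideas: a corrected local momentum [6], the truncation of a zero mode that is not square integrable [9], and a Gronwall argument for the excess energy [10].

## 2. Topological solitons with different radii and their equations of motion

Let $u$ be the sphere-valued field with coordinate $w$, that is, $s$ seen in the rotating frame. With $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$, define

$$g=\frac1{(1+|w|^2)^2},\quad \nu=\frac{1-|w|^2}{1+|w|^2},\quad G=g\nu,\quad D_\mu=\partial_\mu-\frac{2\bar w\,\partial_\mu w}{1+|w|^2},$$

$$\Psi=(\eta,\psi)=(\dot w,\,2\bar\partial w),\qquad \Phi=(\phi,\kappa)=(2\partial w,\,\dot w+2iw).$$

The components are tangent vectors to the sphere, and we write $|\Psi|^2=g(|\eta|^2+|\psi|^2)$, and likewise for $\Phi$. Then $\mathcal H=|\Psi|^2+|\Phi|^2$. The field equation and the equality of mixed derivatives read

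$$D_t\eta+2i\nu\eta=2D_z\psi,\qquad D_t\psi=2D_{\bar z}\eta.\tag{3}$$

Since $D_\mu w=\nu\,\partial_\mu w$, the pair $\Phi$ solves the same linear system. Pairing the two solutions with themselves and with each other shows that $\|\Psi\|_2$ is conserved. It also shows that the momentum density $p=-2g(\eta\bar\phi+\psi\bar\kappa)$ satisfies

$$\dot p=-4\partial(g\psi\bar\phi)-4\bar\partial(g\eta\bar\kappa),\qquad \dot{\mathcal H}=-\partial p-\bar\partial\bar p.\tag{4}$$

The first equation of (3) has the divergence form

$$\partial_t(g\eta)+2iG\eta-2\partial(g\psi)=g_{\bar w}\,(|\eta|^2-|\psi|^2).\tag{5}$$

In the coordinate $1/w$, equation (5) holds with $-G$ in place of $G$. The TS (2) has $\Psi=0$ and mass

$$M(R)=\|\Phi\|_2^2=4\pi N+\frac{4\pi^2R^2}{N^2\sin(\pi/N)}.\tag{6}$$

Consider $n\ge2$ such TS, with constants $\lambda_j\ne0$ and masses $M_j$. For a small speed $v$, the length and time scales of the collision are

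$$a=(v\ell)^{-1/(2N-1)},\qquad T=a/v=a^{2N}\ell,\qquad\text{where }\ell=\log(1/v).\tag{7}$$

For $X\in\mathbb C^n$ put

$$f_j(X)=\sum_{k\ne j}\frac{\lambda_k}{(X_j-X_k)^{N-1}},\qquad K_{jk}=(2N-1)\Big(\delta_{jk}-\frac{N-1}{1+n(N-1)}\Big).$$

The limiting equations of motion, in the slow time $\tau=t/T$, are

$$M_jX_j''=\frac{4\pi i}{(N-1)^2}\sum_{k,k'}\overline{\frac{\partial f_k}{\partial X_j}}\,K_{kk'}\,\frac{df_{k'}}{d\tau}.\tag{8}$$

The matrix $K$ is real and symmetric, so this force does no work.

The initial data are prepared as follows. Centre the $j$-th TS at $aX_j(0)$, boost it about that event to the velocity $vX_j'(0)$, and add the resulting fields $w$ and $\dot w$. We also allow any perturbation of $(s,\dot s)$ that lies in all Sobolev spaces, is $o(v)$ in $H^1\times L^2$, and is $O(1)$ in $H^2\times H^1$.

**Theorem.** *Let $N\ge3$, and let $X(\tau)$, $0\le\tau\le\tau_0$, solve (8) with distinct $X_j$. For small $v$ the solution of the NLSM (1) with these data is smooth for $0\le t\le\tau_0T$. There are centres $z_j(t)$ for which the following hold as $v\to0$, uniformly in $t=T\tau$.*

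*(i) $z_j=aX_j(\tau)+o(a)$. The disc $|z-z_j|\le\sqrt a$ contains energy $M_j+o(1)$, TC $N+o(1)$ and momentum $vM_jX_j'(\tau)+o(v)$.*

*(ii) The field $u$ differs by $o(a^{1-N}/\ell)$, uniformly and in $\dot H^1$, from the map with coordinate*

$$\sum_j\Big(\frac{\lambda_j}{(z-z_j)^N}+\frac{\beta_j}{z-z_j}\Big),\qquad \beta=\frac{a^{1-N}}{2(N-1)\ell}\,K\big[f(X(0))-f(X(\tau))\big].\tag{9}$$

In particular no LP are formed. The next section proves the theorem and then treats three cases:

- two TS of arbitrary radii colliding head-on;
- two TS of equal radii;
- pairs that leave the finite-energy moduli space.

## 3. Interaction of the radially symmetric solitons

Implied constants may depend on $N$, the $\lambda_j$ and the path $X$, but not on $v$. We use $v=a^{1-2N}/\ell$ and $\log a\sim\ell/(2N-1)$ throughout.

**Step 1: collective coordinates.** Put $\zeta_j=z-z_j$, $r_j=|\zeta_j|$ and $r=1+\min_jr_j$. Fix $\delta>0$ with $|X_j-X_k|\ge10\delta$. Let $\theta$ be a smooth cutoff equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Set

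$$\theta_j=\theta(r_j),\quad \chi_j=\theta(r_j/\delta a),\quad A_j=\{\delta a\le r_j\le2\delta a\},\quad P_j=\int\chi_jp.$$

We compare $u$ with the map $U$ whose coordinate is

$$W=\sum_jW_j,\qquad W_j=\frac{\lambda_j+\sum_{m=1}^{N}\sigma_{jm}\zeta_j^{N-m}}{\zeta_j^N-\lambda_j^{-1}\sum_{m=N+2}^{2N}\sigma_{jm}\zeta_j^{2N-m}}.$$

Write $b_j=\sigma_{j1}$, which is the total residue of $W_j$, and $\partial_{jm}=\partial/\partial\sigma_{jm}$. For small $\sigma$ and $r_j\ge1$,

$$|W_j|\lesssim r_j^{-N}+|\sigma|/r_j,\qquad \partial_{jm}W=\zeta_j^{-m}+O(|\sigma|r_j^{-3}),$$

with corresponding bounds on derivatives. In the cores $r_j\le3$, the function $1/W$ and its parameter derivatives are holomorphic and bounded. Sizes in the cores are always measured in the coordinate $1/w$.

Let $h=w-W$, and let $\vartheta\ge0$ be a bump function supported in $(1,2)$. We fix $z_j$ and $\sigma$ by

$$\int\vartheta(r_j)\,h\,\zeta_j^m=0,\qquad m=1,\dots,2N.\tag{10}$$

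At $\sigma=0$, $h=0$ and infinite separation, the Jacobian of (10) is diagonal and invertible, because $\partial W/\partial z_j=N\lambda_j\zeta_j^{-N-1}$ supplies the missing power. The implicit function theorem therefore applies.

A TS boosted to a small velocity $V$ has $\Psi=-\frac12V\Phi+O(|V|^2|\Phi|)$. The overlaps of different TS tend to zero, so

$$\|\Psi\|_2^2=\tfrac14v^2\sum_jM_j|X_j'(0)|^2+o(v^2),\qquad P_j(0)=vM_jX_j'(0)+o(v).\tag{11}$$

At $t=0$ the quantities $|z_j-aX_j(0)|$, $|\sigma|$ and $\sup|u-U|$ are $O(v\sqrt\ell)$. Differentiating (10) and using (11) gives $|\dot z_j|+|\dot\sigma|\lesssim v$.

For a time lag $\Delta\in[a^2,\tau_0T]$ put

$$\omega(\Delta)=\frac v\ell\big(\sqrt\Delta+\Delta a^{-N}\big).$$

Let $t_*\le\tau_0T$ be the supremum of the times up to which the solution is smooth and

$$\sup|u-U|\le a^{-N},\qquad |z_j-z_k|\ge5\delta a,\qquad |\sigma(t)-\sigma(t')|\le\ell\,\omega(\Delta)\ \text{ for }|t-t'|\le\Delta.\tag{12}$$

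Since $\omega(\tau_0T)\lesssim a^{1-N}/\ell$, we have $|\sigma|\lesssim a^{1-N}$. We shall improve each bound in (12).

**Step 2: the remainder.** Let $\rho(t)$ be the $L^2$ norm of $\Psi$ outside the discs $r_j\le\sqrt a$, and put

$$\epsilon=v+a^{1-N}\sum_j\|h\|_{L^2(1\le r_j\le3)}.$$

In the $j$-th core, $\hat h=1/w-1/W$ satisfies $\|\bar\partial\hat h\|_2\lesssim v$. The Cauchy transform gives $\hat h=h_1+\sum_{q\ge0}e_q\zeta_j^q$ with $\|h_1\|_{H^1}\lesssim v$. For $1\le r_j\le3$,

$$h=-wW\hat h=-\lambda_j^2\zeta_j^{-2N}\hat h\,\big(1+O(a^{1-N})\big).$$

Hence (10) gives $|e_q|\lesssim\epsilon$ for $q<2N$. So there is a function $H_j$, holomorphic in the core, with $\|h-H_j\|_{L^2(1\le r_j\le3)}\lesssim\epsilon$. Set

$$F=\Big(1-\sum_j\theta_j\Big)h+\sum_j\theta_jH_j.$$

Outside the cores $\bar\partial h=\psi/2$. Thus $\|\nabla F\|_2=2\|\bar\partial F\|_2\lesssim\epsilon$.

By the energy bound, the mean of $F$ over any disc of radius $v^{-2}$ is $O(v)$. Compare means at the $O(\ell)$ smaller dyadic radii, using the Poincaré and Cauchy–Schwarz inequalities. This bounds the $L^2$ norm of $F$ on any unit disc by $C\sqrt\ell\,\epsilon$. It follows that $\epsilon\lesssim v+a^{1-N}\sqrt\ell\,\epsilon$, and so $\epsilon\lesssim v$.

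The holomorphic part of $\hat h$ is controlled by its norm on $1\le r_j\le3$, which is $O(v\sqrt\ell)$. We obtain

$$\|\nabla F\|_2\lesssim v,\qquad \|\nabla(u-U)\|_2\lesssim v\sqrt\ell,\qquad \|\nabla h\|_{L^2(A_j)}\lesssim\rho+va^{-1/2}.\tag{13}$$

For the last bound, note that $\partial F$ is the Beurling transform of $\bar\partial F$. That transform is an $L^2$ isometry with kernel $-1/\pi z^2$. The part of $\bar\partial F$ in the discs $r_k\le\sqrt a$ has $L^1$ norm $O(v\sqrt a)$, and the rest has $L^2$ norm $O(\rho)$.

**Step 3: smoothness.** Let $y=\|D_t\Psi\|_2$, so that $y(0)\lesssim1$. By (13), $\int|\nabla u|^2$ is uniformly small on discs of a fixed small radius $r_0$. We use Struwe's inequality [11],

$$\|\nabla u\|_4^4\lesssim\sup_z\int_{B(z,r_0)}|\nabla u|^2\cdot\big(\|\nabla^2u\|_2^2+r_0^{-2}\|\nabla u\|_2^2\big).$$

By (3), the tangential part of the Laplacian of $u$ has norm $O(y+v)$, so $\|\nabla^2u\|_2\lesssim1+y$. Integration by parts and the second equation of (3) give $\|\nabla\dot u\|_2\lesssim y+\|\nabla u\|_4\|\dot u\|_4$, so also $\|\nabla\dot u\|_2\lesssim1+y$. Thus $(s+e_3,\dot s)$ is bounded in $H^2\times H^1$ as long as $y\le y(0)+1$.

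The Strichartz estimate [12], with Bernstein's inequality, states that for data $\varphi$ of frequency about $\Lambda$,

$$\|e^{\pm it|\nabla|}\varphi\|_{L^{9/2}_tL^\infty}\lesssim\Lambda^{7/9}\|\varphi\|_2.$$

Let $ds$ be the space-time gradient. The field equation gives $\|\Box s\|_{H^1}\lesssim1+\|ds\|_\infty$. Hence $\|ds\|_{L^{9/2}L^\infty}\lesssim1$ on time intervals of a fixed short length.

Embed tangent vectors in $\mathbb C^3$ by $\xi\mapsto\xi-iJ\xi$, where $J$ is the complex structure. Then (3) becomes the free massless Dirac equation with a source of size $(1+|ds|)|\Psi|$. On a short interval this source is $O(v)$ in $L^1L^2$ and $O(1)$ in $L^1H^1$. Summing over dyadic frequencies,

$$\|\Psi\|_{L^{9/2}L^\infty}\lesssim\sum_{\Lambda\ge1}\Lambda^{7/9}\min(v,\Lambda^{-1})\lesssim v^{2/9}.$$

Now apply $D_t$ to (3). The commutators contain $\dot\nu$ and the curvature, and both carry a factor $\eta$. So

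$$\dot y\lesssim v\,(1+\|ds\|_\infty)\|\Psi\|_\infty,$$

and $y$ grows by $O(v^{11/9})$ on each short interval. For $N\ge3$ we have $T\le v^{-6/5}$, so the total growth is $O(v^{1/45})$. The bound on $y$ therefore persists. As $ds\in L^1L^\infty$, the solution continues smoothly beyond $t_*$.

The $H^2$ bound makes $F$ and $h_1$ locally bounded in $C^{1/2}$. Continuing the comparison of means in Step 2 down to radius $v^2$ gives

$$\sup|F|+\sup|u-U|\lesssim v\sqrt\ell.\tag{14}$$

This improves the first bound in (12).

**Step 4: the interaction integrals.** Define the Hermitian form

$$\Gamma(Z,Y)=\int G(W)\,Z\,\overline Y.$$

Let $Z$ be a parameter derivative of $W$, and let $W'=\partial W$. We have $G(W)\overline{W'}=\bar\partial(g(W)\overline W)$, and $g(W)Z\overline W$ is smooth across the poles. Hence

$$\Gamma(Z,W')=0,\qquad \Gamma(Z,\chi_kW')=-\int\bar\partial\chi_k\,g(W)Z\overline W.\tag{15}$$

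We claim that for all $j,k$,

$$\Gamma(\partial_{jm}W,W_k')=-\frac{\pi\delta_{m1}}{N-1}\overline{\frac{\partial f_j}{\partial z_k}}+\mathcal R,\qquad \Gamma(W_j',W_k')=O(a^{-2N-2}),\tag{16}$$

where $f$ is evaluated at $(z_1,\dots,z_n)$ and $\mathcal R=O(a^{-N-1}+\delta_{m1}|\sigma|/a)$.

By (15) and the translation invariance of $f$, it suffices to take $j\ne k$. Let $Z$ be $\partial_{jm}W$ or $W_j'$. On the support of $\chi_k$ write $W_k'=W'-(W-W_k)'$. Use (15) for the first term. In the second, replace $G$ by 1 and integrate by parts. This gives

$$\Gamma(Z,\chi_kW_k')=-\int\bar\partial\chi_k\,Z\overline{W_k}+O\Big(a^{-N-1}\sup_{\operatorname{supp}\chi_k}|Z|\Big).\tag{17}$$

Let $Z=\partial_{jm}W$. In the remaining part, replacing $(1-\chi_k)G$ by $1-\chi_k-\theta_j$ costs $O(a^{-N-1})$. Integration by parts then cancels the main term of (17) and leaves

$$\int\bar\partial\theta_j\,Z\overline{W_k}=-\pi\delta_{m1}\overline{W_k(z_j)}+O(a^{-N-1}).$$

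Since $W_k(z_j)=\lambda_k(z_j-z_k)^{-N}+O(|\sigma|/a)$, the first claim follows.

For $Z=W_j'$, apply (17) near both cores and replace $G$ by 1 elsewhere. Up to $O(a^{-2N-2})$, what remains is

$$\int\big[\bar\partial\chi_j\,\partial(W_j\overline{W_k})-\partial\chi_j\,\bar\partial(W_j\overline{W_k})\big]=0.$$

This proves (16).

These error bounds can be differentiated. Split each error integral by means of the $\chi_j$, and integrate in $\zeta_j$ on the support of $\chi_j$. The positions then enter only through functions evaluated at distance $\gtrsim a$ from their singularities, so each position derivative gains a factor $1/a$. At that distance the $\sigma$-derivatives of $W_k$ and $W_k'$ are $O(a^{-1})$ and $O(a^{-2})$. Thus

$$|\partial_{z_k}\mathcal R|\lesssim a^{-N-2}+|\sigma|a^{-2},\qquad |\partial_\sigma\mathcal R|\lesssim a^{-1},\tag{18}$$

and the same holds for the conjugate derivatives.

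The mode $\partial_{j1}W$ is not square integrable, so we truncate. For $\max|z_j-z_k|+a\le L\lesssim1/v$ put $Y_{jm}=\theta(r_j/L)\,\partial_{jm}W$. Then

$$\Gamma(\partial_{km'}W,Y_{jm})=\Gamma^0_{jm,km'}+E,\qquad |E|\lesssim\frac\ell a,\quad |\partial_{z_k}E|\lesssim\frac\ell{a^2},\quad |\partial_\sigma E|\lesssim\ell.\tag{19}$$

The only nonzero entries of $\Gamma^0$ are

$$\Gamma^0_{j1,j1}=2\pi\log L+c_{j1},\qquad \Gamma^0_{j1,k1}=2\pi\log\frac L{|z_j-z_k|}+c_0\ \ (j\ne k),\qquad \Gamma^0_{jm,jm}=c_{jm}\ \ (m\ge2),$$

with constants $c_0,c_{jm}$.

For $j=k$, this follows by replacing $W$ with $\lambda_j\zeta_j^{-N}$ and integrating over the angle. For $j\ne k$ and $m+m'\ge3$, the integral of the absolute value is $O(\ell/a)$. For $j\ne k$ and $m=m'=1$, replace the integrand by $\zeta_k^{-1}\theta(r_j/L)/\bar\zeta_j$ at a cost $O(1/a)$, and use

$$\frac{\theta(r_j/L)}{\bar\zeta_j}=\bar\partial\Lambda_j,\qquad \Lambda_j=-2\int_{r_j}^\infty\theta(r'/L)\,\frac{dr'}{r'},\qquad \|\Lambda_j\|_2\lesssim L.\tag{20}$$

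The integral then equals $-\pi\Lambda_j(z_k)$. The derivative bounds in (19) follow as for (18).

For $m\ge2$, the substitution $|w|=e^\xi$ shows that $c_{jm}$ is a positive multiple of

$$-\int_{-\infty}^\infty\tanh\xi\ \operatorname{sech}^2\xi\ e^{-2(N+1-m)\xi/N}\,d\xi.$$

This converges and has the sign of $N+1-m$. Hence $c_{jm}\ne0$.

**Step 5: the deformation of the rings.** Let $Y$ be supported in $r\lesssim1/v$, with $-Y/W^2$ holomorphic for $r_j\le2$. Multiply (5) by $(1-\sum\theta_j)\overline Y$. Multiply its version in the coordinate $1/w$ by $\theta_j$ times the conjugate of $-Y/W^2$. Add and integrate, using

$$G(w)\eta=G(W)\dot W+\partial_t(G(W)h)+O\big(|h|(|w|+|W|)(|\eta|+|\dot W|)\big).$$

The terms containing $\partial\theta_j$ cancel up to $O(|h||\psi||Y|)$. The result is

$$\dot I+2i\,\Gamma(\dot W,Y)+2\int g\psi\,\overline{\bar\partial Y}=O\Big(v\|\dot Y\|_2+\int|h||\dot Y|+v\ell\,(v+\|h\|_\infty)\|Y\|_\infty\Big).\tag{21}$$

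Here $I=\int(g\eta+2iG(W)h)\overline Y$, computed in the same charts. Conditions (10) were not used in this derivation.

Take a time interval of length at most $\Delta\in[a^2,\tau_0T]$. Choose $Y=Y_{jm}$ with $L=C_0\sqrt\Delta$ and $C_0$ large. Since $|\dot Y|\lesssim v/r^2$, the right side of (21) is $O(v^2\ell^{3/2})$.

For $m\ge2$ we have $|I|\lesssim v\ell^{3/2}$ and $\|\bar\partial Y\|_2\lesssim L^{-2}$. For $m=1$ we have $\|\bar\partial Y\|_2\lesssim L^{-1}$, and by (13), (14) and (20),

$$|I|\lesssim\Big|\int F\,\bar\partial\Lambda_j\Big|+v\sqrt\ell\lesssim vL.$$

Therefore

$$\int\Gamma(\dot W,Y_{j1})\,dt=O(v\sqrt\Delta),\qquad \int\Gamma(\dot W,Y_{jm})\,dt=O(\ell^3\omega(\Delta)/a)\quad(m\ge2).\tag{22}$$

To handle $E$ we use Young's dyadic argument [13]. Let $[\varphi]_q$ be the largest oscillation of $\varphi$ over subintervals of length $2^{-q}\Delta$. Comparing Riemann sums on successive dyadic partitions gives

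$$\Big|\int\varphi\,dx\Big|\le\sup|\varphi|\,[x]_0+\sum_{q=1}^{q_*}2^q[\varphi]_q[x]_q+\Delta\,[\varphi]_{q_*}\sup|\dot x|.\tag{23}$$

Take $\varphi=E$, $x=\sigma$ and $2^{-q_*}\Delta\in[a^2,2a^2)$. By (12) and (19),

$$\Big|\int E\,d\sigma\Big|\lesssim\frac{\ell^2\omega(\Delta)}a+\ell v^2a\Delta\lesssim\frac{\ell^2\omega(\Delta)}a.$$

The last inequality uses $va\sqrt T\le a^{2-N}\le1/a$.

Now insert $\dot W=\sum\dot\sigma_{km}\partial_{km}W-\sum\dot z_kW_k'$ into (22), and use (16) and (19). The truncation changes $\Gamma(W_k',Y_{jm})$ by $O(a^{1-N}/L)$ for $m=1$, and by $O(a^{1-N}/L^2)$ for $m\ge2$.

For $m\ge2$, the increment of $\sigma_{jm}$ is then $O(\ell^3\omega(\Delta)/a)$. For $m=1$, the block of $\Gamma^0$ equals

$$\Gamma_L=2\pi\big(\log a\cdot\mathrm{Id}+\log(L/a)\,\mathbf 1\mathbf 1^{\mathsf T}\big)$$

plus a bounded matrix with time derivative $O(v/a)$. Here $\mathbf 1$ is the column of ones. After integration by parts, the bounded matrix contributes $O(\operatorname{osc}b)$. Hence

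$$\Gamma_L\,b\,\Big|_{t}^{t'}=-\frac\pi{N-1}f\,\Big|_{t}^{t'}+O\Big(\operatorname{osc}b+v\sqrt\Delta+v\Delta\Big(a^{-N-1}+\frac{\sup|\sigma|}a+\frac{a^{1-N}}L\Big)\Big).\tag{24}$$

By (12) the right side is $O(\ell\,\omega(\Delta))$, while $\Gamma_L\ge2\pi\log a\gtrsim\ell$. Consequently

$$|\sigma(t)-\sigma(t')|\lesssim\omega(\Delta)\ \text{ for }|t-t'|\le\Delta,\qquad |\sigma|\lesssim a^{1-N}/\ell.\tag{25}$$

This improves the third bound in (12). Only the separation bound can now fail, so $t_*\gtrsim T$.

Use (24) once more, with $\Delta=\tau_0T$ and the bounds (25). Now $\log L=N\log a+O(\log\ell)$, so $\Gamma_L=2\pi\ell K^{-1}+O(\log\ell)$. We obtain

$$b(t)=\frac{K\,[f(z(0))-f(z(t))]}{2(N-1)\ell}+O(a^{1-N}\ell^{-3/2}),\qquad \sigma_{jm}=o(a^{1-N}/\ell)\quad(m\ge2).\tag{26}$$

**Step 6: the force.** First we remove the fast oscillations of $\sigma$. Let $\tilde\sigma$ be its piecewise linear interpolant, with equal steps of length about $a^2\ell^{3/2}$. Let $\tilde W$ have parameters $(z_j,\tilde\sigma)$, and put $\tilde h=w-\tilde W$ and $\tilde\rho=\rho+v\ell^{-1/4}$. By (13), (14) and (25),

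$$|\sigma-\tilde\sigma|\lesssim va\ell^{-1/4},\quad |\dot{\tilde\sigma}|\lesssim\frac{v\ell^{-7/4}}a,\quad |\tilde h|\lesssim v\sqrt\ell+\frac{va\ell^{-1/4}}r,\quad \|\nabla\tilde h\|_{L^2(A_j)}\lesssim\tilde\rho.\tag{27}$$

On $A_j$ we have $|w|\lesssim a^{-N}$ and $|\partial_t\tilde W|\lesssim va^{-2}\ell^{-7/4}$. Write $\chi=\chi_j$. Let $\simeq$ denote equality up to $O(\tilde\rho^2/a)$ and the time derivative of a quantity that is $o(v)$. By (4),

$$\dot P_j\simeq8\int g\,\partial\chi\,\psi\,\overline{\tilde W'}-8i\int\bar\partial\chi\,\eta\,\overline{(\tilde W+\tilde h)}.\tag{28}$$

We first show that the term with $\tilde h$ is negligible. For $\varphi$ supported in $A_j$, equation (5) gives

$$2i\int\eta\bar\varphi=-\frac d{dt}\int g\eta\bar\varphi+\int g\eta\,\overline{\dot\varphi}-2\int g\psi\,\overline{\bar\partial\varphi}+O\big(va^{-2N}\|\varphi\|_2+v^2a^{-N}\|\varphi\|_\infty\big).\tag{29}$$

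Let $\vartheta_a$ be a bump of integral one on $A_j$, of scale $a$ and moving with $z_j$. Put

$$c=\int\vartheta_a\Big(\tilde h+\frac{g\eta}{2i}\Big),\qquad h_0=\tilde h-c.$$

Then $|c|\lesssim v\sqrt\ell$. The Poincaré inequality gives $\|h_0\|_{L^2(A_j)}\lesssim a\tilde\rho$, and (29) with $\varphi=\vartheta_a$ gives $|\dot c|\lesssim\tilde\rho/a^2$.

The function $\varphi=h_0\,\partial\chi$ satisfies $\|\varphi\|_2\lesssim\tilde\rho$ and $\|\dot\varphi\|_2+\|\bar\partial\varphi\|_2\lesssim\tilde\rho/a$. So (29) gives $\int\bar\partial\chi\,\eta\,\overline{h_0}\simeq0$. For the constant part, use $\int\bar\partial\chi=0$ and integrate by parts in time:

$$\bar c\int\bar\partial\chi\,\eta\simeq\bar c\int\bar\partial\chi\,\partial_t\tilde W-\int h_0\,\partial_t(\bar c\,\bar\partial\chi)\simeq0.$$

Next, write $\eta=\partial_t\tilde W+\partial_t\tilde h$ and integrate by parts in time. Since $\|\partial_t(\bar\partial\chi\,\overline{\tilde W})\|_1\lesssim va^{-1}\ell^{-7/4}$,

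$$\int\bar\partial\chi\,\eta\,\overline{\tilde W}\simeq\int\bar\partial\chi\,\partial_t\tilde W\,\overline{\tilde W}.\tag{30}$$

For the first term of (28), apply (21) to $\tilde W$ and $\tilde h$ with $Y=\tilde W_j'-\chi\tilde W'$, cut off at $r_j\approx1/v$. The cutoff errors are $O(v^2a^{-N})$. This $Y$ has no poles, and

$$|Y|\lesssim\frac{a^{1-N}}{(a+r_j)^2},\qquad |\dot Y|\lesssim\frac{va^{-1}\ell^{-7/4}}{(a+r_j)^2}.$$

By (27), $I=o(v)$ and the right side of (21) is $O(v^2a^{-1}\ell^{-1/4})$. We apply (21) once more with $Y=\tilde W_j'-\chi\tilde W'$ cut off in the same way only through these bounds, and note that $\bar\partial Y=-\bar\partial\chi\,\tilde W'$. With (15) this yields

$$8\int g\,\partial\chi\,\psi\,\overline{\tilde W'}\simeq8i\,\Gamma(\partial_t\tilde W,\tilde W_j')+8i\int\bar\partial\chi\,\partial_t\tilde W\,\overline{\tilde W},$$

where $\Gamma$ is taken at $\tilde W$. The error term $O(v^2a^{-1}\ell^{-1/4})$ is not of size $\tilde\rho^2/a$, so from here on $\simeq$ also allows errors $o(v^2/a)$. The last integral cancels against (30) in (28), and

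$$\dot P_j\simeq8i\,\Gamma(\partial_t\tilde W,\tilde W_j').$$

Now insert (16). The terms with $\dot z_k$ are $O(va^{-2N-2})=o(v^2/a)$. To bound $\int\mathcal R\,d\tilde\sigma$, use (23) with $\Delta=\tau_0T$, stopping at the interpolation step. By (18) and (25), $\sup|\mathcal R|\lesssim a^{-N}/\ell$ and $[\mathcal R]_q\lesssim\omega(2^{-q}\Delta)/a$. Hence

$$\Big|\int\mathcal R\,d\tilde\sigma\Big|\lesssim\frac{a^{1-2N}}{\ell^2}+\frac1a\sum_{q\le q_*}2^q\omega(2^{-q}\Delta)^2\lesssim\frac v\ell+\frac{v^2(T\ell+T^2a^{-2N})}{a\ell^2}\lesssim\frac v\ell.$$

In the main term, integration by parts allows us to replace $\tilde b$ by the leading term of (26), at a cost $o(v)$. Therefore, for $0\le t\le t'\le t_*$,

$$P_j\Big|_t^{t'}=\frac{4\pi i}{(N-1)^2\ell}\sum_{k,k'}\int_t^{t'}\overline{\frac{\partial f_k}{\partial z_j}}\,K_{kk'}\,df_{k'}+O\Big(\int_t^{t'}\frac{\rho^2}a\,dt\Big)+o(v).\tag{31}$$

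**Step 7: the limit $v\to0$.** By (13), (14) and (25), the $L^2$ norm of $\Phi$ on $r_j\le\sqrt a$ tends to $\sqrt{M_j}$. Its norm on $\sqrt a\le r_j\le2\delta a$ tends to zero. So (4) gives

$$\frac d{dt}\int\zeta_j\chi_j\mathcal H=P_j-M_j\dot z_j+o(v),\qquad \int\zeta_j\chi_j\mathcal H=o(a).\tag{32}$$

The Cauchy–Schwarz inequality gives $|P_j|\le2\sqrt{M_j}\,\|\Psi\|_{L^2(r_j\le\sqrt a)}+o(v)$. Together with (11),

$$\rho^2\le\sum_j\frac{|P_j(0)|^2-|P_j(t)|^2}{4M_j}+o(v^2).\tag{33}$$

Take any sequence $v\to0$ and regard all quantities as functions of $\tau$. Along a subsequence, $t_*/T$ converges and $z_j/a$ converges uniformly to some $\hat X_j$. By (31), $P_j/v$ converges uniformly to a Lipschitz function, which equals $M_j\hat X_j'$ by (32). We may also assume that $\rho^2/v^2$ has a weak-* limit $\varepsilon(\tau)\ge0$.

By (31) and (7), $\hat X$ satisfies (8) with an additional force $O(\varepsilon)$. Let $\mathcal K=\frac14\sum M_j|\hat X_j'|^2$. The force in (8) does no work, so $|\mathcal K'|\lesssim\varepsilon$. By (33), $\varepsilon\le\mathcal K(0)-\mathcal K(\tau)$. Gronwall's inequality gives $\varepsilon=0$, and hence $\hat X=X$.

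The separation bound in (12) is thus improved as well, so $t_*=\tau_0T$ for small $v$. Statements (i) and (ii) follow from this convergence and from (13), (14) and (26). ∎

**Case: two TS of arbitrary radii.** For $n=2$ put $X=X_1-X_2$ and $\mu=M_1M_2/(M_1+M_2)$. Equation (8) becomes

$$\mu X''=\frac{4\pi iS}{|X|^{2N}}X',\qquad S=N(|\lambda_1|^2+|\lambda_2|^2)+2(N-1)(-1)^N\operatorname{Re}(\lambda_1\bar\lambda_2).$$

Note that $S\ge|\lambda_1|^2+|\lambda_2|^2>0$. Let $\alpha=\arg X$ and $x_0^{2N-1}=2\pi S/((N-1)\mu)$. Both $|X'|$ and

$$\mathcal J=|X|^2\alpha'+x_0^{2N-1}|X|^{2-2N}$$

are conserved. Since $|X|^2|\alpha'|\le|X||X'|$, the distance $|X|$ is bounded below. So for two TS the theorem applies for every $\tau_0$ and every impact parameter.

For a head-on collision with relative speed $v$, take $X'(0)=-X(0)/|X(0)|$. Then $\mathcal J=x_0^{2N-1}|X(0)|^{2-2N}$ and

$$(|X|')^2=1-\big(\mathcal J/|X|-(x_0/|X|)^{2N-1}\big)^2.$$

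After the limit $v\to0$, let $|X(0)|\to\infty$, so that $\mathcal J\to0$. The turning point is simple and tends to $x_0$. The distance of closest approach is therefore

$$d_{\min}\sim\left(\frac{2\pi S}{(N-1)\,\mu\,v\log(1/v)}\right)^{1/(2N-1)}.\tag{34}$$

With $\xi=(x_0/|X|)^{2N-1}$, the total change of $\alpha$ tends to

$$-\frac2{2N-1}\int_0^1\frac{d\xi}{\sqrt{1-\xi^2}}=-\frac\pi{2N-1}.$$

In the centre-of-mass frame, each TS thus leaves with its incoming speed, at the angle $\pi/(2N-1)$ to the line along which it arrived. The angle does not depend on the radii or the phases. For $N=3$, the charge simulated in [1], it is $36^\circ$.

**Case: equal radii.** Let both radii be $R$, and let $\gamma$ be the relative phase. In the same limit, (34) gives

$$\Big(\frac{d_{\min}}R\Big)^{2N-1}\sim\frac{8\pi\,[N+(-1)^N(N-1)\cos\gamma]}{(N-1)\,v\ell}\cdot\frac R{M(R)}.$$

On the ring $r_j=R$, where $|w|\approx1$, the deformation in (9) has size $|\beta_j|/R$. Its maximum during the collision is

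$$\max\frac{|\beta_j|}R\sim\frac{|N+(-1)^N(N-1)e^{i\gamma}|}{2(N-1)\ell}\Big(\frac R{d_{\min}}\Big)^{N-1}.$$

The radius enters only through $R/M(R)$. By (6), the deformation decreases with $R$ up to

$$R_*=\sqrt{N^3\sin(\pi/N)/\pi}$$

and increases beyond it. For $N=3$, $R_*\approx2.73$. The radii $1/2$, $1$ and $2$ used in [1] all lie below this value, which agrees with the trend seen there.

**Case: departure from the finite-energy moduli space.** A stationary Q-lump has finite energy only if its residues sum to zero, and the moduli space approximation imposes this constraint [2,3]. For two TS, (9) gives

$$\beta_1+\beta_2=\frac{a^{1-N}\big(\lambda_2-(-1)^N\lambda_1\big)}{2(N-1)\ell}\big(X(0)^{1-N}-X(\tau)^{1-N}\big).$$

Unless $\lambda_2=(-1)^N\lambda_1$, the constraint is violated at the leading order of the deformation. If $\lambda_2=-(-1)^N\lambda_1$, then $\beta_1=\beta_2$, and the entire leading force comes from the excluded mode. This gives a quantitative form to Sutcliffe's observation [3] that infinite-energy configurations matter for local dynamics.

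## 4. Conclusion

For every $N\ge3$ and all radii and phases, sufficiently slow TS of form (2) go through a collision without decaying into LP. Their centres obey (8), and their deformation is given by (9). The rebound along a deflected path, seen numerically in [1], has the limiting angle $\pi/(2N-1)$. Measured by the deformation, the gain in stability with the radius is governed by $R/M(R)$ and ends at $R=R_*$.

The theorem is asymptotic in $v$ and covers any fixed multiple of the collision time $T$. It gives no numerical threshold speed and does not describe the decay observed at speeds of 0.1–0.2. The limit $t\to\infty$ and the charge $N=2$ are not covered.
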